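\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\diag}{diag}

\title[$L^q$-norm bounds on division algebras]{$L^q$-norm bounds for Hecke--Maass forms on division algebras via decoupling and amplification}
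\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the compact quotient of $\SL(n,\R)/\SO(n)$ attached to a division algebra of degree $n\ge3$, and let $\psi$ be a Hecke--Maass form on $X$ of norm one, with regular spectral parameter of size $\la$. For $2<q<2+\frac8n$, Marshall's local bound is $\|\psi\|_{L^q(X)}\lesssim\la^{\delta(q)}$ with $\delta(q)=\frac{n(n-1)}4(\frac12-\frac1q)$. We improve it by a power throughout this range, and the proportion of the exponent that is saved does not decay with the rank. For example, $\|\psi\|_{L^q(X)}\lesssim\la^{\frac34\delta(q)}$ when $n\ge10$ and $q\le2+\frac2n$, and the proportion saved tends to one half as $q\to2$ and then $n\to\infty$. The proof combines a weighted decoupling inequality for wave packets along maximal flats with a non-concentration theorem for Hecke eigenfunctions on sets of up to roughly half the dimension of the group.
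\end{abstract}

\maketitle

\section{Introduction}

Fix a central division algebra $D$ of degree $n\ge3$ over $\Q$ that splits over $\R$, and a maximal order $\cO\subset D$. The elements of $\cO$ of reduced norm one form a cocompact lattice $\Gamma$ in $G=\SL(n,\R)$. Put $K=\SO(n)$, $Y=\Gamma\backslash G$ and $X=Y/K$. This paper bounds the $L^q$-norms of Hecke--Maass forms on $X$ for every $q$ below the critical exponent, with savings that are comparable to the local exponent itself as $n$ grows.

\subsection{\texorpdfstring{$L^q$}{Lq}-norm bounds for joint eigenfunctions}
On a general compact manifold, the sharp $L^q$ bounds for Laplace eigenfunctions are those of Sogge \cite{Sog88}. In higher rank, better bounds hold for joint eigenfunctions of the invariant differential operators. Let $\fa$ be the space of real diagonal matrices of trace zero. Throughout, $\psi$ is a joint eigenfunction on $X$ with $\|\psi\|_{L^2(X)}=1$ and spectral parameter
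\begin{equation}\label{regular}
\la\nu,\qquad \la\gg1,\quad \nu=\diag(\nu_1,\dots,\nu_n),
\end{equation}
where $\nu$ lies in a fixed compact subset of the open chamber $\nu_1>\dots>\nu_n$ of $\fa$. Set
\[
d=\frac{n(n-1)}2,\qquad q_c=2+\frac8n,\qquad \delta(q)=\frac d2\Bigl(\frac12-\frac1q\Bigr).
\]
Marshall \cite[Theorem 1.1]{Mar16a} proved that
\begin{equation}\label{local}
\|\psi\|_{L^q(X)}\lesssim\la^{\delta(q)}\quad(2\le q<q_c),\qquad
\|\psi\|_{L^{q_c}(X)}\lesssim\la^{\delta(q_c)}(\log\la)^{1/2}.
\end{equation}
He also found the local bound for $q>q_c$, which ends at Sarnak's estimate $\|\psi\|_{L^\infty(X)}\lesssim\la^{d/2}$. For quasimodes these exponents are optimal. Above $q_c$ the extremal examples peak at a point. Below $q_c$ they are beams filling the $\la^{-1/2}$-neighborhood of a maximal flat, a set of volume about $\la^{-d/2}$.

\subsection{\texorpdfstring{$L^q$}{Lq}-norm bounds for Hecke--Maass forms}
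Suppose now that $\psi$ is also an eigenfunction of the unramified Hecke operators. The amplification method of Iwaniec and Sarnak \cite{IS95} then gives a power saving for the sup-norm. In arbitrary rank this is due to Blomer and Maga \cite{BM16} for $\SL(n,\Z)$ and to Marshall \cite{Mar14} for a class of groups that includes ours. For division algebras of odd degree, Toma \cite{Tom21} obtained an explicit saving of order $n^{-3}$ in the exponent. Interpolation carries these savings to $q>q_c$, but no further.

For $q<q_c$ one has to exclude beams. On arithmetic surfaces this follows from Marshall's geodesic restriction bound \cite{Mar16b} and the Kakeya--Nikodym inequality of Blair and Sogge \cite{BS15}. Humphries and Khan \cite{HK25} later found much stronger bounds using $L$-functions. The rank one groups $\SL(2,\mathbb C)$ and $\mathrm U(2,1)$ were treated by Hou \cite{Hou24,Hou25}; see also Gao, Wu and Xi \cite{GWX25}. In higher rank, Marshall \cite{Mar15} improved the local bound for restrictions to maximal flats when $n=3$, and asked whether this leads to a power saving for the global $L^q$-norms with $q$ small. We know of no published improvement of \eqref{local} for any $n\ge3$.

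Our main result gives such a saving in every degree, and the saving is large. Write
\begin{equation}\label{beta}
\beta=\frac{2n^2-7n+4}{16}>0,\qquad \kappa=\frac d2-\beta=\frac{2n^2+3n-4}{16},\qquad q_1=\frac{2(n+1)}{n-1}<q_c .
\end{equation}

\begin{theorem}\label{main}
Let $n\ge3$, and let $\psi$ be an $L^2$-normalized Hecke--Maass form on $X$ with spectral parameter \eqref{regular}. For $2<q<q_c$ put $s=\frac12-\frac1q$ and $t=\frac{n+4}2s\in(0,1)$. Then
\[
\|\psi\|_{L^q(X)}\lesssim_\e\la^{\delta(q)-\sigma(q)+\e},\qquad
\sigma(q)=(1-t)\min\Bigl\{\beta s,\ \frac{\beta}{n+1},\ \frac n{16}\Bigr\}.
\]
\end{theorem}

For instance, if $n\ge8$ and $q=q_1$, the local exponent $\frac{n(n-1)}{4(n+1)}$ is lowered by $\frac{n(n-2)}{32(n+1)}$. For smaller $q$ the relative gain is larger.

\begin{corollary}\label{cor}
If $n\ge10$ and $2<q\le2+\frac2n$, then $\|\psi\|_{L^q(X)}\lesssim\la^{\frac34\delta(q)}$. For every $n\ge3$,
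\[
\|\psi\|_{L^1(X)}\gtrsim_\e\la^{-\frac{2n^2+3n-4}{32}-\e}.
\]
\end{corollary}

The lower bound that follows from \eqref{local} is $\la^{-n(n-1)/8}$, so the exponent is asymptotically halved.

\subsection{Proof strategy}
For $\phi\in L^2(Y)$ and $x=\Gamma gK\in X$, define
\[
\cA\phi(x)=\int_K\int_{H\in\fa,\ |H|\le1}|\phi(gke^H)|^2\,dH\,dk .
\]
This averages $|\phi|^2$ over the unit pieces of all flats through $x$, and $\int_X\cA\phi\sim\|\phi\|_{L^2(Y)}^2$. The first step controls $\psi$ by such averages. It uses no arithmetic. Let $V_\psi\subset L^2(Y)$ be the closed span of the right translates of $\psi$.

\begin{theorem}\label{reduction}
Let $\psi$ be an $L^2$-normalized joint eigenfunction with spectral parameter \eqref{regular}, and let $\{B\}$ be a boundedly overlapping cover of $X$ by balls of radius $\la^{-1/2}$. Given $\e>0$, there are $O(\la^\e)$ smooth functions $\phi_l\in V_\psi$ with $\|\phi_l\|_{L^2(Y)}\lesssim1$ such that, if
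\[
W=1+\sum_l\cA\phi_l,\qquad W_B=\inf_BW,
\]
then
\begin{equation}\label{redL2}
\int_B|\psi|^2\lesssim W_B|B|\qquad\text{for every }B,
\end{equation}
and
\begin{equation}\label{redLq}
\sum_BW_B^{1-q/2}\int_B|\psi|^q\lesssim\la^\e\qquad\text{for }2\le q\le q_1 .
\end{equation}
\end{theorem}

This is proved in Section \ref{sec:reduction}. Inequality \eqref{redLq} is a version, for wave packets along flats, of the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite{GIOW20}, found independently by Du and Zhang. Weighted forms of that theorem appear in \cite{CIW24,CLPY25}. It was extended to manifolds in \cite{ILX22} and applied to Laplace eigenfunctions in \cite{GWX25}. Viewing $\psi$ only as a Laplace eigenfunction would restrict us to $q\le2+O(n^{-2})$. Here the frequencies of $\psi$ are symmetric matrices with prescribed eigenvalues, and we reach $q_1$ by decoupling one row of the matrix at a time.

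It remains to show that $W$ has little mass where it is large. This is the arithmetic step.

\begin{theorem}\label{arith}
Let $\phi\in L^2(Y)$ be an eigenfunction of the unramified Hecke operators with $\|\phi\|_{L^2(Y)}=1$, and let $0<\rho<1$. If $U\subset Y$ is a union of $Z$ balls of radius $\rho$, then
\begin{equation}\label{mass}
\int_U|\phi|^2\lesssim_\e\rho^{-\e}\bigl(\rho^{n/4}+Z\rho^{n(2n-3)/4}\bigr).
\end{equation}
If $E\subset X$ is a union of balls of radius $\rho$, then
\begin{equation}\label{KN}
\int_E\cA\phi\lesssim_\e\rho^{-\e}\Bigl(\rho^{n/4}+\bigl(\rho^{-2\kappa}|E|\bigr)^{4/(n+4)}\Bigr).
\end{equation}
\end{theorem}

Bourgain and Lindenstrauss \cite{BL03} bounded the mass of a Hecke eigenfunction in a single tube, and Silberman and Venkatesh \cite{SV19} did so for division algebras of prime degree. The point of \eqref{mass} is that it handles about $\rho^{-n^2/2}$ balls at once, roughly the square root of the number needed to cover $Y$. We prove it in Section \ref{sec:arith} by amplification. The count that it needs, proved in Section \ref{sec:count}, says that Hecke translates of a point are very well separated. This plays the part of the girth hypothesis in the work of Brooks and Lindenstrauss \cite{BrL13} on graphs. As in \cite{Tom21}, the source of rigidity is that a nonzero element of $D$ has nonzero reduced norm. The gain comes from choosing Hecke operators for which that norm has a denominator of size independent of $n$. The Kakeya--Nikodym estimate \eqref{KN} then follows because few flats can spend much time in $E$.

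\begin{proof}[Proof of Theorem \ref{main}]
Take Theorems \ref{reduction} and \ref{arith} for granted, and suppose first that $q\le q_1$. Hecke operators commute with right translations, so each $\phi_l$ is a Hecke eigenfunction. Put $\alpha=\la^{d/2-(1-t)\beta}$, and let $E$ be the union of the balls with $W_B>\alpha$. By \eqref{redLq},
\[
\|\psi\|_{L^q(X\setminus E)}\lesssim\la^\e\alpha^{s}=\la^{\delta(q)-(1-t)\beta s+\e}.
\]
Since $\int_XW\lesssim\la^\e$, we have $|E|\lesssim\la^\e\alpha^{-1}$, and hence $\la^\kappa|E|\lesssim\la^{-t\beta+\e}$. Apply \eqref{redL2}, and then \eqref{KN} with $\rho=\la^{-1/2}$. The term $1$ in $W$ contributes $|E|\lesssim(\la^\kappa|E|)^{4/(n+4)}$. As $\frac{4t}{n+4}=2s$, we get
\[
\int_E|\psi|^2\lesssim\int_EW\lesssim\la^\e\bigl(\la^{-n/8}+\la^{-2\beta s}\bigr).
\]
Now $\frac1q=\frac{1-t}2+\frac t{q_c}$, so H\"older's inequality and \eqref{local} give
\[
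\|\psi\|_{L^q(E)}\le\|\psi\|_{L^2(E)}^{1-t}\|\psi\|_{L^{q_c}(X)}^t
\lesssim\la^{\delta(q)-(1-t)\min\{\beta s,\,n/16\}+\e}.
\]
This proves the theorem for $q\le q_1$, where $s\le\frac1{n+1}$. For $q_1<q<q_c$, interpolate between the case $q=q_1$ and the bound \eqref{local} at $q_c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $q\le2+\frac2n$, then $s\le\frac1{2(n+1)}$. The minimum in $\sigma(q)$ is then $\beta s$, and $1-t\ge\frac{3n}{4(n+1)}$. Therefore
\[
\frac{\sigma(q)}{\delta(q)}=(1-t)\frac{2n^2-7n+4}{4n(n-1)}\ge\frac{3(2n^2-7n+4)}{16(n^2-1)},
\]
which exceeds $\frac14$ for $n\ge10$. By H\"older's inequality, $\|\psi\|_{L^1(X)}\ge\|\psi\|_{L^q(X)}^{-1/(2s)}$. Taking $q$ close to $2$ gives $\|\psi\|_{L^1(X)}\gtrsim\la^{-\kappa/2-\e}$.
\end{proof}

The saving in Theorem \ref{main} vanishes at $q=q_c$, and we make no claim at that exponent. The regularity of $\nu$ is used in \eqref{local} and in Theorem \ref{reduction}. Theorem \ref{arith} needs no assumption at the real place, but it does need $D$ to be a division algebra, so the argument does not cover $\SL(n,\Z)$.

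\subsection{Notation}
We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$, and $a\sim b$ if also $b\lesssim a$. Constants may depend on $\Gamma$, $q$, $\e$ and the compact set containing $\nu$. The value of $\e$ may change from line to line. A quantity is $O(\la^{-\infty})$ if it is $O(\la^{-C})$ for every $C$. We write $|E|$ for the measure of a set $E$. Balls in $Y$ are taken in a left-invariant Riemannian metric on $G$. Functions on $X$ are identified with functions on $Y$ and on $S=G/K$. The space $X$ may be an orbifold, which affects only the constants.

\section{Reduction to Kakeya--Nikodym estimates}\label{sec:reduction}

This section is devoted to Theorem \ref{reduction}. Fix a large integer $J$, to be chosen in terms of $\e$, and put
\[
R=\la^{1/(2J+6)},\qquad\theta_j=R^{-j}\quad(2\le j\le J).
\]
Thus $\theta_J=R^3\la^{-1/2}$. Constants in this section may depend on $J$.

\subsection{Microlocal decomposition}
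Let $G=NAK$ be the Iwasawa decomposition, with $N$ upper triangular, and define $a(g)\in\fa$ by $g\in Ne^{a(g)}K$. Let $M$ be the group of diagonal matrices in $K$. The flag manifold $\cF=K/M=G/MAN$ has dimension $d$. Write $o\in S$ and $b_0\in\cF$ for the base points. For $x=go$ and $b=kM$ put
\[
\Phi(x,b)=\tr\bigl(\nu\,a(k^{-1}g)\bigr),\qquad e(x,b)=e^{\varrho(a(k^{-1}g))}e^{i\la\Phi(x,b)},
\]
where $\varrho$ is the half sum of the positive roots. We have $\Phi(o,b)=0$, and the cocycle identities (see \cite{Hel08})
\begin{equation}\label{cocycle}
\Phi(gx,gb)=\Phi(x,b)+\Phi(go,gb),\qquad e(gx,gb)=e(x,b)\,e(go,gb).
\end{equation}
The differential of $a$ at the identity takes a matrix to its diagonal part. It follows that, for $H\in\fa$, $u$ strictly upper triangular and $P\in\mathfrak{sl}(n,\R)$,
\begin{gather}
\Phi((1+u)e^Ho,b_0)=\tr(\nu H),\qquad d_b\Phi(e^Ho,b_0)=0,\label{flat}\\
\frac{d}{dr}\Big|_{r=0}\Phi(e^{rP}o,b)=\tr(\xi(b)P),\qquad\text{where }\xi(kM)=k\nu k^{-1}.\label{freq}
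\end{gather}
For the second identity in \eqref{flat}, note that conjugating a skew-symmetric matrix by $e^H$ leaves its diagonal zero. Since $\nu$ is regular, $\xi$ embeds $\cF$ in the space of symmetric matrices.

Fix a $K$-invariant metric on $\cF$. For each $b\in\cF$ we use the pseudo-distance
\[
\fd_b(x,y)=|d_b\Phi(x,b)-d_b\Phi(y,b)|,\qquad x,y\in S.
\]
It is Lipschitz in $(b,x,y)$ on compact sets. By \eqref{cocycle} and \eqref{flat}, for $g$ in a compact set,
\begin{equation}\label{pseudo}
\fd_{gb}(gx,gy)\sim\fd_b(x,y),\qquad \fd_{gb_0}(go,ge^Ho)=0 .
\end{equation}

Give $\cF$ its $K$-invariant probability measure. The formula $\pi(g)v(b)=e(go,b)v(g^{-1}b)$ defines a unitary representation on $L^2(\cF)$, which is irreducible \cite{Kos69}. The vectors $1\in L^2(\cF)$ and $\psi\in V_\psi$ are cyclic and have the same matrix coefficient, namely the spherical function with parameter $\la\nu$. So there is a $G$-equivariant isometry $\iota:L^2(\cF)\to V_\psi$ with $\iota(1)=\psi$. For smooth $v$ let $\ell(v)$ be the value of $\iota(v)$ at the identity. Then
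\begin{equation}\label{ell}
\iota(v)(g)=\ell(\pi(g)v),\qquad\psi(x)=\ell(e(x,\cdot)),\qquad|\ell(v)|\lesssim\la^{n^2}\|v\|_{C^{n^2}(\cF)},
\end{equation}
the last by Sobolev embedding on $Y$.

For $2\le j\le J$ choose a maximal $\theta_j$-separated set $\cF_j\subset\cF$. Give each point of $\cF_{j+1}$ a parent in $\cF_j$ at distance at most $\theta_j$. Write $\tau\prec\omega$ if $\tau\in\cF_J$ descends from $\omega\in\cF_j$, or equals it when $j=J$. Let $\{\chi_\tau\}_{\tau\in\cF_J}$ be a partition of unity, with $\chi_\tau$ supported within $2\theta_J$ of $\tau$ and $\partial^\gamma\chi_\tau=O(\theta_J^{-|\gamma|})$. For $\omega\in\cF_j$ put
\[
\chi_\omega=\sum_{\tau\prec\omega}\chi_\tau,\qquad f_\omega(x)=\ell\bigl(\chi_\omega\,e(x,\cdot)\bigr).
\]
Then $\chi_\omega$ is supported within $3\theta_j$ of $\omega$, and $\psi=\sum_{\omega\in\cF_j}f_\omega$ on $S$. The next lemma will locate the frequencies of these pieces.

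\begin{lemma}\label{support}
Let $F(v,b)=e^{i\langle\zeta(b),v\rangle}c(v,b)$ for $v\in\R^{\dim S}$ and $b\in\cF$. Suppose that $c$ is supported where $|v|\lesssim1$ and $b\in\Sigma$, and that $\partial_v^\alpha\partial_b^\gamma c=O(\la^{|\gamma|})$ and $\partial_b^\gamma\zeta=O(\la)$ for all $\alpha,\gamma$. Then for $q\ge2$ the function $v\mapsto\ell(F(v,\cdot))$ differs by $O(\la^{-\infty})$ in $L^q$ from a function with Fourier support within distance $R$ of $\zeta(\Sigma)$.
\end{lemma}

\begin{proof}
By \eqref{ell} and integration by parts in $v$, its Fourier transform at $\eta$ is
\[
O_C\bigl(\la^{2n^2}(1+\operatorname{dist}(\eta,\zeta(\Sigma)))^{-C}\bigr)
\]
for every $C$. Remove the part where the distance exceeds $R$, and apply the Hausdorff--Young inequality to that part.
\end{proof}

\subsection{Decoupling}
We use the theorem of Bourgain and Demeter \cite[Theorem 1.1]{BD15}. If functions $F_i$ on $\R^{k+1}$ have Fourier supports in the $O(R^{-2})$-neighborhood of a bounded piece of an elliptic paraboloid, lying over boundedly overlapping balls of radius $O(R^{-1})$ in $\R^k$, then
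\begin{equation}\label{BD}
\Bigl\|\sum_iF_i\Bigr\|_{q}\lesssim_\e R^\e\Bigl(\sum_i\|F_i\|_q^2\Bigr)^{1/2}
\end{equation}
for $2\le q\le\frac{2(k+2)}k$. By the theorems of Fubini and Minkowski, the same holds on a larger Euclidean space if the Fourier supports have this form after a surjective affine map to $\R^{k+1}$.

For $z=(z_{ij})_{i<j}\in\R^d$ put $z_{ji}=z_{ij}$, and define $Q=(Q_1,\dots,Q_{n-1})$ by
\[
Q_i(z)=\sum_{j\ne i}\frac{z_{ij}^2}{\nu_j-\nu_i}.
\]

\begin{lemma}\label{rows}
Let $w$ run over a bounded subset of $\R^d$ whose points are $\gtrsim R^{-1}$ apart. Suppose that $F_w$ has Fourier support in
\[
\{(z,z')\in\R^d\times\R^{n-1}:\ |z-w|\lesssim R^{-1},\ |z'-Q(z)|\lesssim R^{-2}\}.
\]
Then \eqref{BD} holds for the functions $F_w$ and $2\le q\le q_1$.
\end{lemma}

\begin{proof}
After splitting into $O(1)$ families, we may assume that the $w$ are distinct points of $R^{-1}\Z^d$. Call $(w_{ij})_{j>i}$ the $i$th row of $w$. Fix the first $i-1$ rows. On the Fourier supports of the corresponding functions, $z_{ji}^2=2w_{ji}z_{ji}-w_{ji}^2+O(R^{-2})$ for $j<i$. Hence there is an affine function $\Lambda$ of the variables $(z_{ji})_{j<i}$ such that
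\[
z'_i-\Lambda(z)=-\sum_{j>i}\frac{z_{ij}^2}{\nu_i-\nu_j}+O(R^{-2}).
\]
The form on the right is definite, uniformly in $\nu$. So \eqref{BD}, with $k=n-i$, decouples the sum according to the value of the $i$th row. This is allowed because $q_1\le\frac{2(k+2)}k$ for $k\le n-1$. Do this for $i=1,\dots,n-1$ in turn.
\end{proof}

Choose $r_0$ so that the ball of radius $r_0-1$ about $o$ maps onto $X$. Let $\Omega_j\subset S$ be the ball of radius $r_0+j/J$ about $o$, and put $\Omega=\Omega_J$. For $x\in\Omega$, $\tau\in\cF_J$ and $\omega\in\cF_j$, define the weights
\begin{gather*}
m_{\tau,j}(x)=\theta_J^d+\sup\bigl\{|f_\tau(y)|^2:\ y\in\Omega,\ \fd_\tau(x,y)\le(J-j)\la^{-1/2}\bigr\},\\
m^\omega_j=\sum_{\tau\prec\omega}m_{\tau,j},\qquad m=\sum_{\tau\in\cF_J}m_{\tau,2}.
\end{gather*}
Note that $m\gtrsim1$ and $m\ge\sum_\tau|f_\tau|^2$.

\begin{proposition}\label{weighted}
For $2\le q\le q_1$,
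\[
\int_{\Omega_2}|\psi|^qm^{1-q/2}\lesssim R^{4d+1}\int_\Omega m .
\]
\end{proposition}

\begin{proof}
Put
\[
I_j=\sum_{\omega\in\cF_j}\int_{\Omega_j}|f_\omega|^q(m_j^\omega)^{1-q/2}.
\]
We will use H\"older's inequality in the form
\begin{equation}\label{holder}
\Bigl(\sum_ic_i\Bigr)^{1-q/2}\Bigl(\sum_ix_i^2\Bigr)^{q/2}\le\sum_ic_i^{1-q/2}x_i^q\qquad(c_i>0,\ x_i\ge0).
\end{equation}
Since $|\psi|^2\lesssim R^{2d}\sum_{\omega\in\cF_2}|f_\omega|^2$ and $q\le4$, it shows that the integral in the proposition is $O(R^{4d}I_2)$. At the other end, $I_J\le\int_\Omega\sum_\tau|f_\tau|^2\le\int_\Omega m$. It therefore suffices to prove that
\begin{equation}\label{step}
I_j\lesssim R^{1/J}I_{j+1}+O(\la^{-\infty})\qquad(2\le j<J).
\end{equation}

Fix $\omega=k_\omega M\in\cF_j$, and write $\theta=\theta_j$ and $r=R^3(\la\theta^2)^{-1}$. Since $R\theta_J\le\theta\le R^{-2}$,
\begin{equation}\label{scales}
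r\le R^{-5},\qquad\la\theta^2r^2\le1,\qquad r\theta\le R^{-1}\la^{-1/2}.
\end{equation}
For $g\in k_\omega NA$ consider the box
\[
\Box=\{g(1+u)e^Ho:\ |u|\le r\theta,\ |H|\le r\},
\]
and let $\Box^*$ be the box with both bounds doubled. For bounded $g$, in the global coordinates $(u,H)\mapsto k_\omega(1+u)e^Ho$, these sets are comparable to Euclidean boxes of the same dimensions. So $\Omega_j$ can be covered by $\la^{O(1)}$ boxes $\Box$ whose doubles lie in $\Omega_{j+1}$ and overlap boundedly. Fix one of them. As $gb_0=\omega$, the set $g^{-1}\operatorname{supp}\chi_\omega$ lies within $O(\theta)$ of $b_0$.

\smallskip\noindent\emph{Step 1: decoupling on the box.}
Let $b$ be within $O(\theta)$ of $b_0$, and put
\[
\Psi(u,H,b)=\Phi((1+u)e^Ho,b)-\tr(\nu H).
\]
By \eqref{flat}, $\Psi(u,H,b_0)=0$ and $d_b\Psi(0,H,b_0)=0$. So on the doubled box all derivatives of $\Psi$ in $(u,H)$ are $O(\theta)$, and those taken in $H$ alone are $O(\theta^2+\theta|u|)=O(\theta^2)$. In the variable $v=(u/(r\theta),H/r)$, every derivative of $\la\Psi$ of order at least two is therefore $O(\la\theta^2r^2)=O(1)$. By \eqref{freq}, the gradient of $\la\Psi$ at $v=0$ is
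\[
\zeta(b)=R^3(z,z'),\qquad z_{ik}=\theta^{-1}\xi(b)_{ik}\quad(i<k),\qquad z'_i=\theta^{-2}(\xi(b)_{ii}-\nu_i).
\]
Here $\sum_{i\le n}z'_i=0$, and we use $z'_1,\dots,z'_{n-1}$ as coordinates on the dual of $\fa$.

Write $b=e^PM$ with $P$ skew-symmetric and $|P|\lesssim\theta$. Expanding $e^P\nu e^{-P}$ gives
\[
\xi_{ik}=(\nu_k-\nu_i)P_{ik}+O(|P|^2)\quad(i\ne k),\qquad
\xi_{ii}-\nu_i=\sum_{k\ne i}(\nu_k-\nu_i)P_{ik}^2+O(|P|^3).
\]
Thus $(\xi_{ik})_{i<k}$ is a coordinate system near $b_0$, and $z'=Q(z)+O(\theta)=Q(z)+O(R^{-2})$.

Let $\chi(v)$ be a smooth cutoff equal to $1$ on $\Box$ and supported in $\Box^*$. By \eqref{cocycle}, Lemma \ref{support} applies to
\[
\chi(v)\,e^{-i\la\tr(\nu H)}f_{\omega'}(g(1+u)e^Ho)
\]
for each child $\omega'$ of $\omega$. After dividing frequencies by $R^3$, and up to negligible errors, these functions satisfy the hypotheses of Lemma \ref{rows}. Consequently
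\begin{equation}\label{box}
\int_\Box|f_\omega|^q\lesssim R^{1/J}\Bigl(\sum_{\omega'}\|f_{\omega'}\|_{L^q(\Box^*)}^2\Bigr)^{q/2}+O(\la^{-\infty}).
\end{equation}

\smallskip\noindent\emph{Step 2: inserting the weights.}
The covector $d_b\Phi((1+u)e^Ho,b)$ vanishes if $u=0$ and either $H=0$ or $b=b_0$. For $b$ as above it is therefore $O(|u|+\theta|H|)=O(r\theta)$. By \eqref{pseudo} and \eqref{scales}, the set $\Box^*$ has $\fd_\tau$-diameter at most $\la^{-1/2}$ for every $\tau\prec\omega$, once $\la$ is large. The triangle inequality now gives $\sup_{\Box^*}m_{\tau,j+1}\le\inf_{\Box}m_{\tau,j}$. Put $c_{\omega'}=\sup_{\Box^*}m_{j+1}^{\omega'}$, so that $\sum_{\omega'}c_{\omega'}\le\inf_\Box m_j^\omega$. All the weights are at least $\theta_J^d$, so \eqref{box} and \eqref{holder} yield
\begin{align*}
\int_\Box|f_\omega|^q(m_j^\omega)^{1-q/2}
&\lesssim R^{1/J}\sum_{\omega'}c_{\omega'}^{1-q/2}\int_{\Box^*}|f_{\omega'}|^q+O(\la^{-\infty})\\
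&\le R^{1/J}\sum_{\omega'}\int_{\Box^*}|f_{\omega'}|^q(m_{j+1}^{\omega'})^{1-q/2}+O(\la^{-\infty}).
\end{align*}
Summing over the boxes and over $\omega$ proves \eqref{step}.
\end{proof}

\subsection{Proof of Theorem \ref{reduction}}
We now construct the functions $\phi_l$. They are microlocal lifts of $\psi$ in the spirit of \cite{SV07}. Fix coordinates $z\in\R^d$ on $\cF$ centered at $b_0$, and a constant $C_1$ that is large in terms of $r_0$. Let $\chi_0$ be a smooth function equal to $1$ on $|z|\le1$ and supported in $|z|\le2$. For $l\in\Z^d$ with $|l|\le R^7$ put
\[
v_l(z)=\theta_J^{-d/2}\chi_0\Bigl(\frac z{C_1\theta_J}\Bigr)\exp\Bigl(\frac{i\langle l,z\rangle}{C_1\theta_J}\Bigr),\qquad\phi_l=\iota(v_l).
\]
There are $O(R^{7d})$ of these functions, each of norm $O(1)$.

Suppose that $v\in C^\infty(\cF)$ satisfies
\begin{equation}\label{bump}
\operatorname{supp}v\subset\{|z|\le C_1\theta_J\},\qquad\partial^\gamma v=O\bigl((R^6/\theta_J)^{|\gamma|}\bigr)\quad\text{for all }\gamma.
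\end{equation}
Expand $v$ in a Fourier series of period $2\pi C_1\theta_J$, and multiply the series by $\chi_0(z/C_1\theta_J)$. The coefficients are bounded in $\ell^2$, and the terms with $|l|>R^7$ sum to $O(\la^{-\infty})$ in every $C^k$-norm. By \eqref{ell} and the Cauchy--Schwarz inequality, for $h$ in a compact subset of $G$,
\begin{equation}\label{dominate}
|\ell(\pi(h)v)|^2\lesssim\theta_J^d\Bigl(1+\sum_l|\phi_l(h)|^2\Bigr).
\end{equation}

\begin{lemma}\label{majorant}
If $x\in\Omega$ and $x'\in S$ are at distance at most $3\la^{-1/2}$, then $m(x)\lesssim W(x')$.
\end{lemma}

\begin{proof}
Write $x'=go$. For $\tau\in\cF_J$ let $K_\tau$ be the set of $k\in K$ for which $gkb_0$ is within $\theta_J$ of $\tau$. These sets have measure $\sim\theta_J^d$ and overlap boundedly. Take $h=gke^H$ with $k\in K_\tau$ and $|H|\le1$, and take $y\in\Omega$ with $\fd_\tau(x,y)\le J\la^{-1/2}$. By \eqref{cocycle},
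\[
f_\tau(y)=\ell(\pi(h)v),\qquad v(b)=\chi_\tau(hb)\,e(h^{-1}y,b).
\]
We check that $v$ satisfies \eqref{bump}. The support condition holds because $hb_0=gkb_0$ is within $\theta_J$ of $\tau$. By \eqref{pseudo}, $\fd_{hb_0}(x',ho)=0$, and so
\[
\fd_\tau(y,ho)\le\fd_\tau(y,x)+\fd_\tau(x,x')+\fd_\tau(x',ho)\lesssim\theta_J .
\]
For $b\in\operatorname{supp}v$ it follows that $|d_b\Phi(h^{-1}y,b)|\sim\fd_{hb}(y,ho)\lesssim\theta_J$. The phase $\la\Phi(h^{-1}y,b)$ thus has first derivatives $O(\la\theta_J)=O(R^6/\theta_J)$ and higher derivatives $O(\la)=O(R^6/\theta_J^2)$. This gives \eqref{bump}.

Now \eqref{dominate} shows that
\[
m_{\tau,2}(x)\lesssim\theta_J^d\Bigl(1+\sum_l|\phi_l(gke^H)|^2\Bigr)\qquad(k\in K_\tau,\ |H|\le1).
\]
Average over $k\in K_\tau$ and over $H$, and sum over $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Lift each ball $B$ to a ball in $S$, still called $B$, whose double lies in $\Omega_2$. By Lemma \ref{majorant}, $m\lesssim W_B$ on $2B$, and $\int_\Omega m\lesssim\int_XW\lesssim R^{7d}$. So Proposition \ref{weighted} bounds the left side of \eqref{redLq} by $O(R^{11d+1})$. Choosing $J$ large proves \eqref{redLq} and the bound on the number of $\phi_l$.

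For \eqref{redL2}, let $go$ be the center of $B$. Use the coordinates $v\mapsto g\exp(\la^{-1/2}v)o$, with $v$ symmetric of trace zero. The derivatives of $\la\Phi(\exp(\la^{-1/2}v)o,b)$ in $v$ of order at least two are $O(1)$ on $2B$, and the gradient at $v=0$ is $\la^{1/2}\xi(b)$. Let $\chi$ be a cutoff equal to $1$ on $B$ and supported in $2B$. By Lemma \ref{support}, up to a negligible error, $\chi f_\tau$ has Fourier support within $O(R^3)$ of $\la^{1/2}\xi(g^{-1}\tau)$. As $\tau$ runs over $\cF_J$ these points are $\gtrsim R^3$ apart, since $\xi$ is an embedding. By Plancherel's theorem,
\[
\int_B|\psi|^2\lesssim\int_{2B}\sum_\tau|f_\tau|^2+O(\la^{-\infty})\lesssim\int_{2B}m\lesssim W_B|B|.\qedhere
\]
\end{proof}

\section{Improved Kakeya--Nikodym estimates}\label{sec:arith}

Here we deduce Theorem \ref{arith} from two counting statements, Propositions \ref{separation} and \ref{flats}.

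\subsection{Hecke--Maass forms}
Identify $D\otimes\R$ with $M_n(\R)$. For $\gamma\in D$ of positive reduced norm put $\bar\gamma=\nrd(\gamma)^{-1/n}\gamma\in G$. At each prime $p$ where $D$ is unramified, identify $\cO_p$ with $M_n(\Z_p)$.

A \emph{type} is a family $\mu=(\mu_p)$ of vectors $\mu_p=(\mu_{p,1}\ge\dots\ge\mu_{p,n})\in\Z^n$ that vanish at the ramified primes and at all but finitely many primes. Put $p^{\mu_p}=\diag(p^{\mu_{p,1}},\dots,p^{\mu_{p,n}})$ and
\begin{gather*}
\Gamma(\mu)=\{\gamma\in D^\times:\ \nrd(\gamma)>0,\ \gamma\in\cO_p^\times p^{\mu_p}\cO_p^\times\text{ for all }p\},\\
h(\mu)=\prod_pp^{\sum_i|\mu_{p,i}|},\qquad w(\mu)=\prod_pp^{-\frac12\sum_i(n+1-2i)\mu_{p,i}}.
\end{gather*}
The normalized Hecke operator of type $\mu$ acts on $L^2(Y)$ by
\[
T(\mu)f(g)=w(\mu)\sum_{\gamma\in\Gamma\backslash\Gamma(\mu)}f(\bar\gamma g).
\]
A Hecke--Maass form is a joint eigenfunction on $X$ that is an eigenfunction of every $T(\mu)$.

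By strong approximation, these operators satisfy the relations of the spherical Hecke algebras of the groups $\GL(n,\Q_p)$. In particular they commute, and $T(\mu)$ is the product of its factors at the different primes. The adjoint of $T(\mu)$ is obtained by reversing and negating each $\mu_p$, which changes neither $h$ nor $w$. The Satake transform of the factor at $p$ is the Hall--Littlewood polynomial $P_{\mu_p}(x;p^{-1})$, so the structure constants are fixed polynomials in $p^{-1}$ \cite[Chapters III and V]{Mac95}.

Let $T_p$ and $S_p$ be the operators with $\mu_p=(1,0,\dots,0)$ and $\mu_p=(1,0,\dots,0,-1)$ respectively, and with all other components zero. Then $S_p$ is self-adjoint, and
\begin{align}
T_pT_p^*&=S_p+(1+p^{-1}+\dots+p^{1-n}),\label{rel1}\\
S_p^2&=c_0+c_1S_p+\sum_\mu c_\mu T(\mu),\label{rel2}
\end{align}
with all coefficients $O(1)$. In the last sum $\mu$ is supported at $p$, the positive entries of $\mu_p$ are $(2)$ or $(1,1)$, and its negative entries are $(-2)$ or $(-1,-1)$. These types satisfy
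\begin{equation}\label{types}
h(\mu)=p^4,\qquad w(\mu)\le p^{4-2n}.
\end{equation}
For $n=3$, an amplifier based on \eqref{rel1} was used by Holowinsky, Ricotta and Royer \cite{HRR14}.

\subsection{Proof of (\ref{mass})}
The following bound for Hecke returns is proved in Section \ref{sec:count}.

\begin{proposition}\label{separation}
Let $g\in G$ and $0<\rho<1$, and suppose that $h(\mu)\le\rho^{-n}$. Then any ball of radius $\rho$ in $Y$ contains $\Gamma\bar\gamma g$ for only $O(1)$ cosets $\gamma\in\Gamma\backslash\Gamma(\mu)$.
\end{proposition}

\begin{proof}[Proof of \eqref{mass}]
We may assume that $\rho$ is small. Put $L=\rho^{-n/4}$ and $f=1_U\phi$, and write $\|\cdot\|$ for the norm of $L^2(Y)$. If $h(\mu)\le L^4$, Proposition \ref{separation} shows that $T(\mu)1_U$ and $T(\mu)^*1_U$ are $O(Zw(\mu))$ pointwise. Since
\[
2|f(\bar\gamma g)f(g)|\le|f(g)|^21_U(\bar\gamma g)+|f(\bar\gamma g)|^21_U(g),
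\]
we obtain
\begin{equation}\label{schur}
|\langle T(\mu)f,f\rangle|\lesssim Zw(\mu)\|f\|^2\qquad\text{if }h(\mu)\le L^4 .
\end{equation}
Let $p\in[L/2,L]$ be an unramified prime. By \eqref{rel2}, \eqref{types} and \eqref{schur},
\[
\|S_pf\|^2\lesssim\|f\|^2+\|S_pf\|\,\|f\|+ZL^{4-2n}\|f\|^2,
\]
and hence
\begin{equation}\label{diagonal}
\|S_pf\|^2\lesssim(1+ZL^{4-2n})\|f\|^2 .
\end{equation}

We next choose the amplifier. Suppose that for at least half of these primes the eigenvalue of $S_p$ on $\phi$ has modulus at least $\frac12$. In that case let $\cT_1,\dots,\cT_I$ be the corresponding operators $S_p$. Otherwise, by \eqref{rel1}, for at least half of the primes the eigenvalue of $T_p$ has modulus at least $2^{-1/2}$. Then we group those primes into disjoint pairs $\{p,p'\}$, and let $\cT_1,\dots,\cT_I$ be the products $T_pT_{p'}$.

In both cases $I\gtrsim L/\log L$, and each $\cT_i$ has an eigenvalue of modulus at least $\frac12$ on $\phi$. For $i\ne j$ the product $\cT_j\cT_i^*$ is a single operator $T(\mu)$, with $h(\mu)\le L^4$ and $w(\mu)\sim L^{2-2n}$. Also, $\|\cT_i^*f\|^2$ is bounded by the right side of \eqref{diagonal}. In the second case this follows from \eqref{rel1} and the identity
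\[
\|T_p^*T_{p'}^*f\|^2=\langle T_pT_p^*f,T_{p'}T_{p'}^*f\rangle .
\]

Choose numbers $\alpha_i$ of modulus one so that $\cT=\sum_i\alpha_i\cT_i$ has eigenvalue at least $I/2$ on $\phi$. Since $\langle\phi,f\rangle=\|f\|^2$,
\[
\tfrac14I^2\|f\|^4\le|\langle\cT\phi,f\rangle|^2\le\|\cT^*f\|^2
\lesssim\bigl(I(1+ZL^{4-2n})+I^2ZL^{2-2n}\bigr)\|f\|^2 .
\]
Therefore $\|f\|^2\lesssim(L^{-1}+ZL^{3-2n})\log L$, which is \eqref{mass}.
\end{proof}

\subsection{Proof of (\ref{KN})}
For $E\subset X$ and $y\in Y$, the time that the flat through $y$ spends in $E$ is
\[
\cR_E(y)=\bigl|\{H\in\fa:\ |H|\le1,\ ye^HK\in E\}\bigr| .
\]
Our second count, also proved in Section \ref{sec:count}, says that this is seldom large.

\begin{proposition}\label{flats}
For every measurable $E\subset X$ and $0<\eta\lesssim1$,
\[
|\{y\in Y:\cR_E(y)\ge\eta\}|\lesssim_\e\eta^{-\frac{n+4}2-\e}|E|^2 .
\]
\end{proposition}

\begin{proof}[Proof of \eqref{KN}]
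Put $U_\eta=\{\cR_E\ge\eta\}$. By the right invariance of the measure on $Y$,
\begin{equation}\label{layer}
\int_E\cA\phi=\int_Y|\phi|^2\cR_E=\int_0^{O(1)}\Bigl(\int_{U_\eta}|\phi|^2\Bigr)d\eta .
\end{equation}
Let $E^+$ be the $C\rho$-neighborhood of $E$. As $E$ is a union of balls of radius $\rho$, we have $|E^+|\lesssim|E|$. If $C$ is large enough, then $\cR_{E^+}\ge\eta$ on the $\rho$-neighborhood of $U_\eta$. Apply Proposition \ref{flats} to $E^+$, and recall that $\dim Y=n^2-1$. It follows that $U_\eta$ is covered by
\[
Z\lesssim\rho^{1-n^2}\eta^{-\frac{n+4}2-\e}|E|^2
\]
balls of radius $\rho$. Observe that $n^2-1-\frac{n(2n-3)}4=4\kappa$. Put $\eta_0=(\rho^{-2\kappa}|E|)^{4/(n+4)}$. We may assume that $E$ is nonempty, so $\eta_0$ is bounded below by a fixed power of $\rho$. For $\eta\ge\eta_0$, inequality \eqref{mass} now gives
\[
\int_{U_\eta}|\phi|^2\lesssim\rho^{-\e}\bigl(\rho^{n/4}+(\eta_0/\eta)^{\frac{n+4}2}\bigr).
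\]
For $\eta<\eta_0$ we bound this integral by $1$. Inserting both estimates in \eqref{layer} gives $\int_E\cA\phi\lesssim\rho^{-\e}(\rho^{n/4}+\eta_0)$.
\end{proof}

\section{Counting}\label{sec:count}

The bound for Hecke returns rests on a lower bound for a determinant.

\begin{lemma}\label{det}
If $\gamma_1,\gamma_2\in\Gamma(\mu)$ are distinct, then $|\det(\bar\gamma_1-\bar\gamma_2)|\ge h(\mu)^{-1}$.
\end{lemma}

\begin{proof}
Put $h_\pm=\prod_pp^{\sum_i\max(0,\pm\mu_{p,i})}$. Then $h(\mu)=h_+h_-$, and every element of $\Gamma(\mu)$ has reduced norm $h_+/h_-$.

Let $p$ be a prime with $\mu_p\ne0$. Every minor of $p^{\mu_p}$, of any size, lies in $h_-^{-1}\Z_p$. By the Cauchy--Binet formula the same is true of $\gamma_1$ and $\gamma_2$, viewed in $M_n(\Q_p)$. The determinant of $\gamma_1-\gamma_2$ is a signed sum of products of a minor of $\gamma_1$ with the complementary minor of $\gamma_2$, so it lies in $h_-^{-2}\Z_p$. At every other prime, $\gamma_1-\gamma_2\in\cO_p$. Hence $\nrd(\gamma_1-\gamma_2)\in h_-^{-2}\Z$. This number is not zero, because $D$ is a division algebra. Therefore
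\[
|\det(\bar\gamma_1-\bar\gamma_2)|=\frac{h_-}{h_+}\,|\nrd(\gamma_1-\gamma_2)|\ge\frac1{h_+h_-}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{separation}]
Let $\Gamma g_0$ be the center of the ball. Each coset in question has a representative $\gamma$ for which $z_\gamma=g_0^{-1}\bar\gamma g$ is within $O(\rho)$ of the identity in operator norm. Since $g_0$ and $g$ have determinant one, Lemma \ref{det} gives
\[
\|z_{\gamma_1}-z_{\gamma_2}\|^n\ge|\det(\bar\gamma_1-\bar\gamma_2)|\ge\rho^n
\]
for distinct cosets. A set of diameter $O(\rho)$ in $M_n(\R)$ contains only $O(1)$ points that are $\rho$ apart.
\end{proof}

To count flats we use that two points in general position lie on a single flat, as in Drury's treatment of the X-ray transform \cite{Dru83}. The failure of general position is measured by $\Delta(H)=\prod_{i<j}|H_i-H_j|$.

\begin{lemma}\label{vandermonde}
For $0<a<\frac2n$ and $r>0$ we have $|\{H\in\fa:|H|\le2,\ \Delta(H)\le r\}|\lesssim_ar^a$.
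\end{lemma}

\begin{proof}
By symmetry we may assume that $H_1>\dots>H_n$. List the gaps $H_i-H_{i+1}$ in increasing order as $g_1\le\dots\le g_{n-1}$. Each factor $H_i-H_j$ is a sum of consecutive gaps, and is at least the one that comes last in this list. Let $e_k$ be the number of factors for which that gap is $g_k$. Then $\Delta(H)\ge\prod_kg_k^{e_k}$.

The sum $e_1+\dots+e_k$ counts the factors built only from the first $k$ gaps of the list. It is therefore at most $\frac{k(k+1)}2\le\frac{kn}2$, with equality when $k=n-1$. Partial summation gives $\sum_k(e_k-\frac n2)\log g_k\ge0$, that is,
\[
\Delta(H)\ge\prod_{i=1}^{n-1}(H_i-H_{i+1})^{n/2}.
\]
The gaps are linear coordinates on $\fa$, so $\Delta^{-a}$ is locally integrable. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flats}]
Consider
\[
F(y)=\iint_{|H|,|H'|\le1}1_E(ye^H)\,1_E(ye^{H'})\,\Delta(H'-H)\,dH\,dH' .
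\]
Suppose that $\cR_E(y)\ge\eta$. By Lemma \ref{vandermonde}, if $c>0$ is small enough, then for each $H$ the set of $H'$ with $\Delta(H'-H)\le c\,\eta^{n/2+\e}$ has measure at most $\eta/2$. Hence $F(y)\gtrsim\eta^{2+n/2+\e}$.

On the other hand, the right invariance of the measure on $Y$ gives
\[
\int_YF\lesssim\int_Y1_E(y)\int_K\int_{|H|\le2}1_E(yke^H)\,\Delta(H)\,dH\,dk\,dy .
\]
In the polar coordinates $(k,H)\mapsto ke^Ho$, the volume on $S$ has density proportional to $\prod_{i<j}|\sinh(H_i-H_j)|$, which is at least $\Delta(H)$. A ball of bounded radius in $S$ covers $X$ a bounded number of times. So the inner double integral is $O(|E|)$, and $\int_YF\lesssim|E|^2$. The proposition follows from Markov's inequality.
\end{proof}

\end{document}
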